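\documentclass[a4paper,12pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\h}{\mathrm{H}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\KC}{\mathrm{KC}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\spec}{\mathrm{Spec}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}

\title{Function fields of curves over $p$-adic fields and non-real function fields of curves over number fields are $C_1^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be the function field of a curve over a $p$-adic field, or a non-real function field of a curve over a number field. We show that $\K_2(F)$ is generated by norms from the closed points of any hypersurface of degree at most $N$ in $\PP^N_F$. This is the property $C_1^2$ conjectured by Kato and Kuzumaki. For function fields in $n$ variables over a non-archimedean local field, we prove the property $C_1^{n+1}$ away from the residue characteristic, and in full if the local field has positive characteristic. The proofs use Kato complexes of simplicial schemes, Galois fixed points on Berkovich spaces, and approximation on curves.

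\paragraph{Keywords :} Berkovich spaces, Fano hypersurfaces, Galois cohomology, Kato--Kuzumaki conjecture, Milnor $K$-theory, Simplicial schemes.
\end{abstract}

\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

\paragraph{General context.}
Let $X$ be a scheme of finite type over a field $F$. The norms from the residue fields of the closed points of $X$ generate a subgroup $\N_q(X/F)$ of the Milnor group $\K_q(F)$. Following Kato and Kuzumaki \cite{KK}, the field $F$ is called $C_i^q$ if $\N_q(X/L)=\K_q(L)$ for every finite extension $L/F$ and every hypersurface $X\subset\PP^N_L$ of degree $d$ with $d^i\leqslant N$. They conjectured that a perfect field is $C_i^q$ exactly when its cohomological dimension is at most $i+q$.

There are counterexamples \cite{Mer,CTM}, built from infinite towers of function fields. The conjecture is still expected for the usual fields of arithmetic and geometry. Izquierdo \cite{Izq} proved it for function fields of complex varieties; see \cite{GK} for further geometric cases. On the arithmetic side, Wittenberg \cite{Wit} proved that $p$-adic fields and totally imaginary number fields are $C_1^1$.

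The next arithmetic fields are function fields of curves over these. They have cohomological dimension $3$, so they should be $C_1^2$. The closest earlier result is due to Izquierdo and Lucchini Arteche.

\begin{thm}[\cite{ILA}]
The function field of a smooth projective curve over a $p$-adic field $k$ is $C_2^2$. If the curve has a point over the maximal unramified extension of $k$, then its function field $F$ satisfies $\N_2(X/F)=\K_2(F)$ for all hypersurfaces $X\subset\PP^N_F$ of degree at most $N$.
\end{thm}

Gambardella \cite{Gam} extended this to curves over higher local fields, with a similar assumption on points. The assumption is lost in finite extensions of $F$, so the theorem does not give $C_1^2$ even for $\mathbb{Q}_p(t)$.

\paragraph{Content of the paper.}
We prove $C_1^2$ for all $p$-adic curves, and for curves over number fields.

\begin{thm}[{Th.~\ref{thm curves} and Th.~\ref{thm global}}]\label{thm A}
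The following fields are $C_1^2$ :
\begin{enumerate}
\item function fields in one variable over a $p$-adic field;
\item non-real function fields in one variable over a number field.
\end{enumerate}
Over such a field $F$ one also has $\N_2(X/F)=\K_2(F)$ for every smooth projective rationally connected variety $X$.
\end{thm}

In higher dimension we obtain the following.

\begin{thm}[{Th.~\ref{thm local}}]\label{thm B}
Let $F$ be a function field in $n$ variables over a non-archimedean local field of residue characteristic $p$. If $F$ has characteristic $p$, it is $C_1^{n+1}$. If $F$ has characteristic $0$ and $X\subset\PP^N_F$ is a hypersurface of degree $d\leqslant N$, then $\K_{n+1}(F)/\N_{n+1}(X/F)$ is killed by the largest power of $p$ dividing $d$.
\end{thm}

We do not settle the $p$-primary part in characteristic $0$ when $n\geqslant 2$.

Several ideas come from earlier work. The use of coherent Euler characteristics in such questions is due to Esnault, Levine and Wittenberg \cite{ELW,Wit}. Computing Kato homology by descent from regular schemes follows \cite{GS,Jan,KS,KelS}. The passage from local fields to number fields is modelled on the Hasse norm principle of Kato and Saito \cite{KaS}. The first part of Theorem~\ref{thm A} is proved by reduction to the results of \cite{ILA} for curves with a rational point.

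\paragraph{Plan.}
Section~\ref{sec prelim} states the results that we quote and proves three preliminary lemmas.

Section~\ref{sec nerve} expresses $\K_q(F)/\N_q(X/F)$ through the Kato complexes of the powers of $X$, and proves a descent theorem for these complexes.

Section~\ref{sec local} treats function fields over local fields.

Section~\ref{sec appl} deduces the case of number fields.

\paragraph{Some notation.}
\begin{itemize}
\item The letter $\ell$ is a prime and $\Lambda=\mathbb{Z}/\ell$. When $\ell$ is invertible, $\Lambda(j)=\mu_\ell^{\otimes j}$. Cohomology of schemes and fields is \'etale cohomology, and $M^\vee$ is the $\Lambda$-dual of $M$.
\item $Y_{(a)}$ is the set of points of $Y$ whose closure has dimension $a$.
\item For a morphism $Y\to T$ and $m\geqslant -1$, we write $Y^{[m]}$ for the $(m+1)$-fold fibre power of $Y$ over $T$, so that $Y^{[-1]}=T$. These schemes form the augmented \v{C}ech nerve.
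\item If $C$ is a covariant or contravariant functor from schemes to complexes, $C(Y/T)$ is the total complex of the $C(Y^{[m]})$, $m\geqslant-1$. The part of degree $a$ of $C(Y^{[m]})$ has total degree $a+m$. We say that $C$ \emph{has descent along} $Y\to T$ if $C(Y/T)$ is acyclic.
\end{itemize}

\section{Some preliminaries}\label{sec prelim}

\subsection{Norm groups}

\begin{defi}
A scheme $X$ over a field is \emph{admissible} if it is projective, geometrically connected, and $\chi(X,\OO_X)=1$.
\end{defi}

\begin{ex}\label{ex}
Hypersurfaces of degree $d\leqslant N$ in $\PP^N$ are admissible, whatever their singularities. So are smooth projective rationally connected varieties in characteristic $0$. If $F$ is a function field in one variable over a field $k$ of characteristic $0$, both kinds of $F$-schemes have a point over $F\otimes_k\bar k$, by Tsen's theorem and by \cite{GHS}.
\end{ex}

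The group $\K_q(F)/\N_q(X/F)$ is killed by the degree of any zero-cycle on $X$, hence by $d$ for a hypersurface of degree $d$. For $X\neq\emptyset$, its $\ell$-primary part therefore vanishes as soon as
\[ \K_q(F)=\N_q(X/F)+\ell\,\K_q(F). \]
Taking norms, we see that it is enough to check this equality over a finite extension of degree prime to $\ell$.

\begin{lemma}\label{lem spec}
Let $X$ be proper over a field $F$ of characteristic $0$, and let $V$ be a smooth integral $F$-variety with a rational point. If $\alpha\in\K_q(F)$ maps into $\N_q(X/F(V))$, then $\alpha\in\N_q(X/F)$.
\end{lemma}

\begin{proof}
Let $E/F$ be an extension with a discrete valuation trivial on $F$, with uniformizer $\pi$ and residue field $\kappa$. If $\alpha_E\in\N_q(X/E)$, then $\{\pi\}\cdot\alpha_E\in\N_{q+1}(X/E)$. Residues commute with norms and $X$ is proper, so $\alpha_\kappa\in\N_q(X/\kappa)$. Apply this successively to a regular system of parameters at the rational point.
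\end{proof}

The hypersurface statement of \cite{ILA} is deduced there from a result on arbitrary proper varieties. We need the following case of it.

\begin{thm}[\cite{ILA}]\label{thm ILA}
Let $F$ be the function field of a smooth projective curve with a rational point over a $p$-adic field $k$. Let $Z$ be a proper $F$-scheme with $\chi(Z,\OO_Z)=1$, and let $k'/k$ be a finite Galois extension. Then $\K_2(F)$ is generated by $\N_2(Z/F)$ and the norms from $k'F$. In particular $\N_2(Z/F)=\K_2(F)$ if $Z(\bar kF)\neq\emptyset$.
\end{thm}

In \cite{ILA} the quotient is shown to be killed by a power of the Euler characteristic of any coherent sheaf on $Z$. By d\'evissage of coherent sheaves, it does not matter whether $Z$ is assumed integral.

\subsection{Kato complexes}\label{subsec kato}

Let $Y$ be of finite type over a field in which $\ell$ is invertible, and let $d\geqslant 0$. The Kato complex $\KC^d(Y)$ has in homological degree $a$ the group
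\[ \bigoplus_{y\in Y_{(a)}}\h^{a+d}\big(\kappa(y),\Lambda(a+d-1)\big). \]
Its differentials are residues. It is covariant for proper morphisms through corestriction, and contravariant for extensions of the base field \cite{Kat,Ros}. Up to sign, it is a row of the niveau spectral sequence of \'etale homology \cite{JSS}.

We consider two kinds of base rings $R$. For each we define a covariant functor $C$ and a contravariant functor $P$ on projective $R$-schemes.

\begin{itemize}
\item[(L)] $R$ is the ring of integers of a non-archimedean local field $K$, and $\ell\in R^\times$. Here $C(Y)$ is Kato's complex with terms $\bigoplus_{y\in Y_{(a)}}\h^{a+1}(\kappa(y),\Lambda(a))$, and $P(Y)$ is the group of locally constant functions $Y\to\Lambda$ vanishing on $Y_K$.
\item[(G)] $R=k$ is a number field. Here $C(Y)$ is the cone of $\KC^2(Y)\to\bigoplus_v\KC^2(Y_{k_v})$, where $v$ runs over all places, and $P(Y)$ is the group of all locally constant functions $Y\to\Lambda$.
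\end{itemize}

In case (L), the group $\h_0C$ of the finite residue field is $\Lambda$, by evaluation at Frobenius. In case (G), $\h_0C(\spec\,k)=\Lambda$, by the sum of the local invariants. Pushing forward from each connected component on which $P$ is non-zero gives a natural map $P(Y)\to C(Y)^\vee$.

\begin{thm}[Kerz--Saito, Jannsen]\label{thm kato}
If $Y$ is regular, then $P(Y)\to C(Y)^\vee$ is a quasi-isomorphism.
\end{thm}

Take $Y$ connected. In case (L) the theorem says that $C(Y)$ is acyclic if $Y$ is flat, and has homology $\Lambda$ in degree $0$ if $Y$ lies over the residue field \cite{KS}. In case (G) it says that $C(Y)$ has homology $\Lambda$ in degree $0$, which is Kato's conjecture over number fields \cite{Jan}.

A projective morphism $Y\to T$ is an \emph{$\ell'$-envelope} if each point of $T$ has a preimage whose residue extension is finite of degree prime to $\ell$. This class is stable under composition and base change. In cases (L) and (G), every projective $R$-scheme has a regular $\ell'$-envelope, by Gabber's alteration theorem \cite{IT} and Noetherian induction.

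\begin{lemma}\label{lem env}
The functor $C$ has descent along $\ell'$-envelopes.
\end{lemma}

\begin{proof}
It suffices to treat each Kato complex occurring in $C$. Filter by the dimension of the image in $T$. The graded pieces are sums, over the points $t\in T$, of the analogous complexes for $Y_t\to\spec\,\kappa(t)$. Choose $\kappa'/\kappa(t)$ of degree prime to $\ell$ with $Y_t(\kappa')\neq\emptyset$. By restriction and corestriction, the homology over $\kappa(t)$ injects into the homology over $\kappa'$. The latter is zero, because a section contracts the \v{C}ech nerve.
\end{proof}

\subsection{Berkovich spaces}\label{subsec berk}

For a scheme $Z$ of finite type over a complete non-archimedean field $H$, possibly trivially valued, $Z^\an$ denotes the topological space of its analytification \cite{Ber}. Let $\Omega$ be the completed algebraic closure of $H$ and $G_H$ the absolute Galois group. Then $Z^\an=Z_\Omega^\an/G_H$.

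Every point over $\Omega$ is universal \cite[\S3]{Poi}. Thus a point $x\in X_\Omega^\an$ defines, for each $\Omega$-scheme $Z$ of finite type, a map
\begin{equation}\label{eq section}
\sigma_x:Z^\an\to(X_\Omega\times Z)^\an ,
\end{equation}
sending $z$ to the point given by the tensor norm on $\mathcal{H}(x)\widehat\otimes_\Omega\mathcal{H}(z)$. It is a section of the projection, and by \emph{loc.\ cit.} it is continuous and natural in $Z$.

Now let $R$ be a field or a complete discrete valuation ring. For an $R$-algebra $B$, let $\mathcal{M}(B)$ be the space of multiplicative seminorms on $B$ bounded by $1$. For a projective $R$-scheme $Y$, these spaces glue to a compact Hausdorff space $|Y|$. An open subset $U\subset Y$ gives a \emph{closed} subset $|U|\subset|Y|$. The fibre of $|Y|\to|T|$ at a point $u$ is $(Y\times_T\spec\,\mathcal{H}(u))^\an$.

Let $A(Y)$ be a functorial cochain complex computing the sheaf cohomology $\h^*(|Y|,\Lambda)$, for example the Alexander--Spanier complex. A map of presheaves of complexes on projective $R$-schemes is a \emph{local equivalence} if each cohomology class of its cone dies on some $\ell'$-envelope.

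\begin{lemma}\label{lem locacyclic}
The map $\h^0(Y,\Lambda)\to A(Y)$ is a local equivalence.
\end{lemma}

\begin{proof}
By Noetherian induction, it is enough to show that for $Z$ integral, the colimit of $A(Z')$ over the blow-ups $Z'\to Z$ is quasi-isomorphic to $\Lambda$. The limit of the $Z'$ is the Riemann--Zariski space $\mathfrak{Z}$ of valuation rings of $\kappa(Z)$ containing the image of $R$.

A quasi-compact open $U\subset\mathfrak{Z}$ comes from open subsets $U'\subset Z'$. Let $|U|$ be the limit of the compact spaces $|U'|$. By Mayer--Vietoris for finite closed covers, $U\mapsto \mathrm{R}\Gamma(|U|,\Lambda)$ is a sheaf of complexes on $\mathfrak{Z}$. By continuity of cohomology for compact spaces, its global sections are the above colimit, and its stalk at a valuation ring $V$ is $\mathrm{R}\Gamma(\mathcal{M}(V),\Lambda)$.

The ring $V$ has finite rank. The space $\mathcal{M}(V)$ consists of the trivial absolute values at the primes of $V$, with consecutive primes joined by a segment. It is a point or a closed interval, so the stalk is $\Lambda$. Finally $\mathfrak{Z}$ is irreducible, so the constant sheaf on it is flasque.
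\end{proof}

\section{Kato complexes of \v{C}ech nerves}\label{sec nerve}

Subsection~\ref{subsec h1} relates norm groups to \v{C}ech nerves. Subsection~\ref{subsec fixed} shows that the \v{C}ech nerve of an admissible scheme is acyclic for Berkovich spaces, and Subsection~\ref{subsec descent} carries this over to Kato complexes.

\subsection{The norm quotient as a homology group}\label{subsec h1}

\begin{prop}\label{prop h1}
Let $F$ be a field with $\ell\in F^\times$ and $\mathrm{cd}_\ell(F)\leqslant d$, where $d\geqslant1$. Let $X$ be proper and geometrically connected over $F$. Then
\[ \K_{d-1}(F)\big/\big(\N_{d-1}(X/F)+\ell\,\K_{d-1}(F)\big)\simeq\h_1\big(\KC^d(X/F)\big). \]
\end{prop}

\begin{proof}
For $f:Y\to\spec\,F$ proper, put $\h_j(Y)=\h^{d-j}(Y,f^!\Lambda(d-1))$, and let $\KH_a(Y)$ be the homology of $\KC^d(Y)$. The niveau spectral sequence reads
\[ E^1_{a,b}=\bigoplus_{y\in Y_{(a)}}\h^{a+d-b}\big(\kappa(y),\Lambda(a+d-1)\big)\Rightarrow\h_{a+b}(Y). \]
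It vanishes for $b<0$, and its row $b=0$ is $\KC^d(Y)$. So $\KH_0(Y)=\h_0(Y)$, and there is a natural exact sequence
\begin{equation}\label{eq niveau}
\bigoplus_{y\in Y_{(0)}}\h^{d-1}\big(\kappa(y),\Lambda(d-1)\big)\to\h_1(Y)\to\KH_1(Y)\to0 .
\end{equation}
If $Y$ is geometrically connected, the Hochschild--Serre spectral sequence gives $\h_0(Y)=\h_0(F)$ and an exact sequence
\begin{equation}\label{eq HS}
\h^d\big(F,\h^1(Y_{\bar F},\Lambda)^\vee(d-1)\big)\to\h_1(Y)\to\h_1(F)\to0 .
\end{equation}

This applies to all the $X^{[m]}$. Hence the augmented complex of the $\KH_0(X^{[m]})$ is exact. Since $\KH_a(F)=0$ for $a>0$, the group $\h_1(\KC^d(X/F))$ is the cokernel of
\[ \partial=\mathrm{pr}_{1*}-\mathrm{pr}_{2*}:\KH_1(X\times X)\to\KH_1(X). \]
The map $\partial$ is onto on $\h^1(-_{\bar F},\Lambda)^\vee$, as one sees using an $\bar F$-point of $X$. The functor $\h^d(F,-)$ is right exact. So \eqref{eq HS} shows that
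\[ \h_1(X\times X)\xrightarrow{\ \partial\ }\h_1(X)\to\h_1(F)\to0 \]
is exact. By \eqref{eq niveau}, our cokernel is then the quotient of $\h_1(F)=\h^{d-1}(F,\Lambda(d-1))$ by the corestrictions from closed points of $X$. The norm residue theorem \cite{V2} finishes the proof.
\end{proof}

\subsection{Galois fixed points}\label{subsec fixed}

\begin{lemma}\label{lem devissage}
Let a pro-$\ell$ group $\Gamma$ act compatibly on a field $\kappa$ and on a projective $\kappa$-scheme $Y$. If no point of the scheme $Y$ is fixed, then $\ell$ divides $\chi(Y,\mathcal{F})$ for every equivariant coherent sheaf $\mathcal{F}$.
\end{lemma}

\begin{proof}
We use Noetherian induction on the reduced support $Z$ of $\mathcal{F}$. Filtering by powers of the ideal of $Z$, we may assume that $\mathcal{F}$ is an $\OO_Z$-module. Let $Z_i$ be the irreducible components of $Z$. The kernel and cokernel of the equivariant map $\mathcal{F}\to\bigoplus_i\mathcal{F}|_{Z_i}$ have smaller support. Thus $\chi(\mathcal{F})\equiv\sum_i\chi(\mathcal{F}|_{Z_i})$ modulo $\ell$. The terms of this sum are constant on $\Gamma$-orbits. No $Z_i$ is stable, since its generic point would be fixed. So every orbit has size divisible by $\ell$.
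\end{proof}

\begin{prop}\label{prop fixed}
Let $X$ be projective over a complete non-archimedean field $H$, with $\chi(X,\OO_X)$ prime to $\ell$. Every pro-$\ell$ subgroup $\Gamma\subset G_H$ fixes a point of $X_\Omega^\an$.
\end{prop}

\begin{proof}
If $H$ is trivially valued, Lemma~\ref{lem devissage} gives a fixed point of the scheme $X_\Omega$, and we take the trivial absolute value on its residue field. Assume now that $H$ is not trivially valued and that there is no fixed point.

Embed $X$ in $\PP^N_H$, with coordinates $T_i$. For a form $s$ of degree $m$, the function $\|s\|=|s|/\max_i|T_i|^m$ is continuous on $X_\Omega^\an$. Such functions separate points, even when the coefficients of $s$ are required to be algebraic over $H$. Given $x$, choose $g\in\Gamma$ with $gx\neq x$, and such a form with $\|s\|(x)\neq\|s\|(gx)$. Replacing $s$ by a scalar multiple of a power, we can arrange that
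\begin{equation}\label{eq separate}
\text{one of }\|s\|(x),\ \|s\|(gx)\text{ is }<1\text{ and the other is }>1 .
\end{equation}
This condition is open in $x$. By compactness, there is a finite $\Gamma$-stable set $\Sigma$ of forms such that every $x$ satisfies \eqref{eq separate} for some $s\in\Sigma$ and $g\in\Gamma$.

Each $s\in\Sigma$ defines a morphism $[s:T_0^m:\dots:T_N^m]$ to $\PP^{N+1}$. Let $\cX$ be the schematic closure of $X_\Omega$ in $\PP^N\times\prod_{s\in\Sigma}\PP^{N+1}$ over the valuation ring of $\Omega$. It is flat and projective, hence of finite presentation. So its special fibre $Y$ satisfies $\chi(Y,\OO_Y)=\chi(X,\OO_X)$. The group $\Gamma$ acts semilinearly on $\cX$, permuting the factors.

The reduction map $X_\Omega^\an\to Y$ is equivariant. It is surjective by \cite[Prop.~2.4.4]{Ber}, because the canonical reduction of an affinoid surjects onto the special fibre of any flat affine formal model. The reduction of $x$ in the factor indexed by $s$ is $[1:0:\dots:0]$ if $\|s\|(x)>1$, and has first coordinate $0$ if $\|s\|(x)<1$. By \eqref{eq separate}, no point of $Y$ is fixed. This contradicts Lemma~\ref{lem devissage}.
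\end{proof}

\begin{prop}\label{prop top}
Let $R$ be a field or a complete discrete valuation ring, and $f:Y\to T$ a morphism of projective $R$-schemes. If $f$ is an $\ell'$-envelope, or if $f$ is flat and all its fibres satisfy $\chi(\OO)=1$, then $A$ has descent along $f$.
\end{prop}

\begin{proof}
Let $u\in|T|$, $H=\mathcal{H}(u)$ and $X=Y\times_T\spec\,H$. By proper base change for compact spaces, it is enough to show that for each $j$, the augmented complex
\begin{equation}\label{eq complex}
\big(\h^j((X^{[m]})^\an,\Lambda)\big)_{m\geqslant-1}
\end{equation}
is exact.

Let $\Gamma$ be a Sylow $\ell$-subgroup of $G_H$. It fixes a point $x\in X_\Omega^\an$. In the flat case this is Proposition~\ref{prop fixed}. In the other case $X$ has a closed point of degree prime to $\ell$, and $\Gamma$ fixes one of the geometric points above it.

Put $W_m=(X_\Omega^{[m]})^\an$. The maps $\sigma_x:W_m\to W_{m+1}$ of \eqref{eq section} are $\Gamma$-equivariant. They satisfy $d_0\sigma_x=\mathrm{id}$ and $d_{i+1}\sigma_x=\sigma_xd_i$, where the $d_i$ are the face maps. Hence the augmented complex of the $\h^j(W_m/\Gamma,\Lambda)$ is exact.

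The projection $\pi:W_m/\Gamma\to W_m/G_H$ has profinite fibres, so $\mathrm{R}\pi_*\Lambda=\pi_*\Lambda$. Open subgroups containing $\Gamma$ have index prime to $\ell$. So $G_H/\Gamma$ carries an invariant $\Lambda$-valued measure of mass $1$. Averaging defines a retraction $\pi_*\Lambda\to\Lambda$ compatible with the face maps. Therefore \eqref{eq complex} is a direct summand of an exact complex.
\end{proof}

\subsection{Descent}\label{subsec descent}

\begin{thm}\label{thm descent}
In cases {\rm(L)} and {\rm(G)}, the functor $C$ has descent along every flat morphism of projective $R$-schemes whose fibres satisfy $\chi(\OO)=1$.
\end{thm}

\begin{proof}
In case (G), put $A'=A$. In case (L), let $A'(Y)$ be the homotopy fibre of $A(Y)\to A(Y_K)$, where $|Y_K|$ is formed over the base ring $K$. By Proposition~\ref{prop top}, $A'$ has descent along $\ell'$-envelopes and along the morphisms of the statement. So it suffices to connect $A'$ and $C^\vee$ by natural quasi-isomorphisms.

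We claim that both maps in $C^\vee\leftarrow P\to A'$ are local equivalences. For the first one, use Theorem~\ref{thm kato} and regular envelopes. For the second one in case (G), use Lemma~\ref{lem locacyclic}. In case (L), an $\ell'$-envelope of $Y_K$ extends to one of $Y$ : take a projective closure and add the special fibre. So Lemma~\ref{lem locacyclic} lets us replace $A'$ by the complex $[\h^0(Y,\Lambda)\to\h^0(Y_K,\Lambda)]$. This is a resolution of $P(Y)$ when $Y$ is a disjoint union of integral schemes, which proves the claim.

The $\ell'$-envelopes define a Grothendieck topology. For a presheaf $D$ of complexes in non-negative degrees, let $LD(Y)$ be the hypercohomology complex of its sheafification. The functor $L$ turns local equivalences into quasi-isomorphisms, so $LC^\vee\simeq LP\simeq LA'$.

Suppose that $D$ has descent along $\ell'$-envelopes. Then the cone of $D\to LD$ also has descent, so its lowest non-zero cohomology presheaf pulls back injectively to envelopes. But each of its classes dies on an envelope. Hence this cone is acyclic. This applies to $A'$ and, by Lemma~\ref{lem env}, to $C^\vee$.
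\end{proof}

\section{Function fields over local fields}\label{sec local}

\subsection{Statement}

By Example~\ref{ex}, the next two results imply Theorem~\ref{thm B} and the $p$-adic part of Theorem~\ref{thm A}. Note that both classes of fields are stable under finite extensions.

\begin{thm}\label{thm local}
Let $K$ be a non-archimedean local field of residue characteristic $p$. Let $F/K$ be finitely generated of transcendence degree $n$, and let $X$ be admissible over $F$. Then $\K_{n+1}(F)/\N_{n+1}(X/F)$ is killed by a power of $p$. It is zero if $K$ has characteristic $p$.
\end{thm}

\begin{thm}\label{thm curves}
Let $F$ be a function field in one variable over a $p$-adic field $k$. Let $X$ be admissible over $F$, with $X(F\otimes_k\bar k)\neq\emptyset$. Then $\N_2(X/F)=\K_2(F)$.
\end{thm}

\paragraph{Sketch of the proofs.}
Theorem~\ref{thm local} comes from Theorem~\ref{thm descent} by passing to the generic point. For Theorem~\ref{thm curves} it is enough to work modulo norms from a cyclic extension $F(c^{1/\ell})$. The question is then local on the analytic curve, and the region where $c$ is close to $1$ plays no role. We build a second curve which has a rational point and is very close to the first one outside this region. Theorem~\ref{thm ILA} applies to it, and a cut-off function brings the resulting norms back to $F$.

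\subsection{Proof of Theorem \ref{thm local}}

\paragraph{Step 1 : Primes $\ell\neq p$.}
We are in case (L). Choose an integral projective $R$-scheme $S$ with function field $F$, and a flat projective morphism $\cX\to S$ with generic fibre $X$. For this, start from any projective model of $F$ and take the closure of the graph of the rational map to the Hilbert scheme.

By Theorem~\ref{thm descent}, $C(\cX_T/T)$ is acyclic for every closed subscheme $T\subset S$. The quotient of $C(\cX/S)$ by the filtered union of the $C(\cX_T/T)$, $T\neq S$, is therefore acyclic. This quotient involves only the points above the generic point of $S$. It is $\KC^{n+2}(X/F)$, shifted by $n+1$. Since $\mathrm{cd}_\ell(F)=n+2$, Proposition~\ref{prop h1} shows that the $\ell$-primary part vanishes.

\paragraph{Step 2 : The prime $p$ in characteristic $p$.}
Put $r=n+1$, so that $[F:F^p]=p^r$. The group $\K_r(F)/p$ injects into $\Omega^r_F$ by \cite[Th.~2.1]{BK}. It is thus generated by symbols $\{a_1,\dots,a_r\}$ whose entries form a $p$-basis. By the projection formula, such a symbol is the norm of $\{a_1^{1/p},\dots,a_r^{1/p}\}$. Hence the norms $\K_r(F^{1/p^m})\to\K_r(F)/p$ are onto for all $m$. It remains to find a zero-cycle of degree prime to $p$ on $X$ over the perfect closure of $F$.

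We use a standard Frobenius argument. Over a perfect field, the absolute Frobenius $\varphi$ of $X$ is finite. On the Grothendieck group of coherent sheaves, $\varphi_*$ preserves $\chi$. It acts as $p^i$ on the $i$-th graded piece of the filtration by dimension of support. So $\prod_{i=1}^{\dim X}(\varphi_*-p^i)[\OO_X]$ is the class of a zero-cycle. Its degree $\prod_i(1-p^i)$ is prime to $p$. \qed

\subsection{Proof of Theorem \ref{thm curves}}

The theorem follows from the next statement.

\begin{prop}\label{prop cyclic}
Let $F$ and $X$ be as in Theorem~\ref{thm curves}, with $\mu_\ell\subset F$. Let $L=F(c^{1/\ell})$ be an extension of degree $\ell$. Then
\[ \K_2(F)=\N_2(X/F)+\N_{L/F}\K_2(L). \]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm curves}]
Fix $\ell$. Choose a finite Galois extension $M/F$ containing $\mu_\ell$, with $X(M)\neq\emptyset$. To treat the $\ell$-primary part, we may replace $F$ by the fixed field of a Sylow $\ell$-subgroup. Then $\mu_\ell\subset F$, and $M/F$ is a tower of cyclic extensions of degree $\ell$. Applying Proposition~\ref{prop cyclic} at each stage gives $\K_2(F)=\N_2(X/F)+\N_{M/F}\K_2(M)=\N_2(X/F)$.
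\end{proof}

\begin{center}
\underline{\textit{Proof of Proposition \ref{prop cyclic}}}
\end{center}

Fix a symbol $\alpha=\{a,b\}\in\K_2(F)$.

\paragraph{Step 1 : Reduction to a local condition.}
For a function field $E$ in one variable over $k$, let $V(E)$ be the analytification of its smooth projective curve. It is compact. A point $v\in V(E)$ is either a closed point of the curve or an absolute value on $E$ extending that of $k$. In both cases there is a completion $E_v$. Each $f\in E$ gives a continuous function $v\mapsto|f|_v\in[0,\infty]$; at a closed point this is the absolute value of $f(v)$. For $E'/E$ finite, one has $E'\otimes_EE_v=\prod_{w|v}E'_w$. We use the same notation for finite products of function fields.

Fix $0<\delta<|\ell|^2$. By Hensel's lemma,
\begin{equation}\label{eq hensel}
|f-1|_v\leqslant\delta\ \Longrightarrow\ f\in E_v^{\times\ell}.
\end{equation}
Multiplying $c$ by an $\ell$-th power, we may assume that it is transcendental over $k$. Put $t=1/(c-1)$ and
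\[ W=\{v\in V(F)\ :\ |t|_v\leqslant1/\delta\}. \]
We shall construct $\gamma\in\N_2(X/F)$ such that
\begin{equation}\label{eq goal}
\gamma=\alpha\ \text{ in }\K_2(F_v)/\ell\qquad\text{for all }v\in W .
\end{equation}

This is sufficient. Outside $W$, the element $c$ is an $\ell$-th power in $F_v$. So the class $(c)\cup(\alpha-\gamma)\in\h^3(F,\Lambda(3))$ dies in $F_v$ for every $v\in V(F)$. These fields include the completions at all codimension $1$ points of a regular proper model. By Kato's Hasse principle \cite[Prop.~5.2]{Kat}, which allows $\ell=p$, the class is zero. Finally, the kernel of $(c)\cup-$ on $\K_2(F)$ is $\N_{L/F}\K_2(L)$, by the norm residue theorem, \cite[Prop.~5.2]{V1} and a transfer argument.

\paragraph{Step 2 : A nearby curve with a rational point.}
Write $F=k(t)(y)$ with $y$ integral over $k[t]$. Let $\Phi\in k[t][Y]$ be the minimal polynomial of $y$, of degree $e$, and put $B=k[t][y]$. Every element of $B$ is bounded on $W$. Write
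\[ a=\Psi_a(y)/h,\qquad b=\Psi_b(y)/h,\qquad\Psi_a,\Psi_b\in k[t][Y],\quad h\in k[t]. \]
A non-zero element of $B$ divides its norm in $k[t]$. So there is a non-zero $D\in k[t]$ divisible in $B$ by each of $\Phi'(y)$, $\Psi_a(y)$ and $\Psi_b(y)$.

Choose $M\geqslant0$ such that $g=\deg(D^2t^M)$ is prime to $e$, and $g/e$ exceeds the degrees of all coefficients of $\Phi$. For $\varepsilon\in k^\times$, consider
\[ \Phi_\varepsilon(Y)=\Phi(Y)+\varepsilon D^2t^M . \]
Its Newton polygon at $t=\infty$ is a single segment, whose slope has denominator $e$. So $F'=k(t)[Y]/(\Phi_\varepsilon)$ is a field, totally ramified over $t=\infty$. Thus \emph{the smooth projective curve of $F'$ has a $k$-point}.

Let $y'\in F'$ be the class of $Y$, and put $a'=\Psi_a(y')/h$ and $b'=\Psi_b(y')/h$. The algebra $E=F\otimes_{k(t)}F'$ is finite \'etale over $F$ and over $F'$. Put $z=(y'-y)/D\in E$. Then $E=F[Z]/(Q)$, with $Z\mapsto z$, where
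\[ Q(Z)=\frac{\Phi_\varepsilon(y+DZ)}{D\,\Phi'(y)}=\varepsilon q_0+Z+q_2Z^2+\dots+q_eZ^e . \]
The $q_j$ lie in $B$ and do not depend on $\varepsilon$. By the choice of $D$, we also have
\begin{equation}\label{eq ratio}
a'/a=1+z\,\Theta_a(z),\qquad b'/b=1+z\,\Theta_b(z),
\end{equation}
with $\Theta_a,\Theta_b\in B[Z]$ independent of $\varepsilon$.

Let $\beta\geqslant1$ bound on $W$ all the $q_j$ and all coefficients of $\Theta_a$ and $\Theta_b$. Choose real numbers $\eta,\rho$ and elements $\lambda,\varepsilon\in k^\times$ such that
\[ 0<\eta<|\lambda|<\rho<\delta/\beta,\qquad|\varepsilon|\,\beta\leqslant\eta . \]
Let $v\in W$. The map $Z\mapsto Z-Q(Z)$ is a contraction of the closed disc of radius $\rho$, and it preserves the closed disc of radius $\eta$. So $Q$ has exactly one root of absolute value at most $\rho$ over an algebraic closure. This root is simple, lies in $F_v$, and has absolute value at most $\eta$. (If $v$ is a closed point, argue in the residue field and lift the root by Hensel's lemma.) Together with \eqref{eq hensel} and \eqref{eq ratio}, this gives :

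\begin{quote}
$(\ast)$ Above each $v\in W$ there is exactly one point $\tilde v\in V(E)$ with $|z|_{\tilde v}\leqslant\rho$. It satisfies $|z|_{\tilde v}\leqslant\eta$ and $E_{\tilde v}=F_v$. The elements $a'/a$ and $b'/b$ are non-zero $\ell$-th powers in $E_{\tilde v}$.
\end{quote}

\paragraph{Step 3 : Norms on the nearby curve.}
Let $X'$ be the Weil restriction of $X_E$ along $E/F'$. It is projective, and geometrically it is a product of conjugates of $X$. So $\chi(X',\OO_{X'})=1$. Moreover $X'(F'\otimes_k\bar k)=X(E\otimes_k\bar k)\neq\emptyset$. By Theorem~\ref{thm ILA}, we get $\{a',b'\}\in\N_2(X'/F')$.

If $X'$ has a point over a finite extension $L'/F'$, then $X$ has a point over every factor of $E\otimes_{F'}L'$. Extending scalars to $E$, we obtain a finite sum
\begin{equation}\label{eq norms}
\{a',b'\}_E=\sum_i\N_{E_i/E}\{f_i,g_i\},
\end{equation}
where each $E_i$ is a finite field extension of a factor of $E$ and $X(E_i)\neq\emptyset$.

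\paragraph{Step 4 : Cutting off the other sheets.}
By $(\ast)$, the preimage of $W$ in $V(E_i)$ is the disjoint union of two compact sets. These are $W_i^0$, where $|z|\leqslant\eta$, and $W_i^1$, where $|z|\geqslant\rho$. The following is a form of Runge approximation.

\begin{lemma}
There is $f_i'\in E_i^\times$ such that $|f_i'/f_i-1|\leqslant\delta$ on $W_i^0$ and $|f_i'-1|\leqslant\delta$ on $W_i^1$.
\end{lemma}

\begin{proof}
We drop the index $i$. If $W^0$ or $W^1$ is empty, take $f'=1$ or $f'=f$ respectively. Otherwise $z$ is transcendental over $k$.

Let $u_0\in k[Z]$ be the product of the minimal polynomials of the values $z(x)$, where $x$ runs over the zeros of $f$ in $W^0$. Define $u_1$ in the same way from the poles of $f$ in $W^1$ at which $z$ is finite. The roots of $u_0$ have absolute value at most $\eta$, and those of $u_1$ at least $\rho$. On $W^0$, the function $|u_0(z)|$ is bounded and $|u_1(z)|$ is a non-zero constant. On $W^1$, we have $|u_0(z)|=|z|^{\deg u_0}$, and $|u_1(z)/z^{\deg u_1}|$ is bounded. So for $m$ large, the function
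\[ \zeta=(z/\lambda)^m\,u_0(z)/u_1(z) \]
satisfies $|\zeta|\leqslant1/2$ on $W^0$ and $|\zeta|\geqslant2$ on $W^1$. It vanishes at the zeros of $f$ in $W^0$, and has poles at the poles of $f$ in $W^1$.

For $N$ large, $\zeta^N/f$ has no pole on $W^0$, so it is bounded there by compactness. Hence it tends uniformly to $0$ on $W^0$ as $N\to\infty$. Likewise $f/\zeta^N$ tends uniformly to $0$ on $W^1$. Put $f'=(f+\zeta^N)/(1+\zeta^N)$. The identities
\[ \frac{f'}{f}=\frac{1+\zeta^N/f}{1+\zeta^N},\qquad f'=\frac{1+f/\zeta^N}{1+\zeta^{-N}} \]
show that $f'$ has the required properties for $N$ large.
\end{proof}

Now put
\[ \gamma=\sum_i\N_{E_i/F}\{f_i',g_i\}\in\N_2(X/F). \]
Let $v\in W$. The image of $\gamma$ in $\K_2(F_v)/\ell$ is the sum of the local norms over all points $w\in V(E_i)$ above $v$. By \eqref{eq hensel}, the points of $W_i^1$ contribute $0$. The remaining points are exactly those above $\tilde v$, and at these $f_i'$ may be replaced by $f_i$. By \eqref{eq norms}, the sum is $\{a',b'\}$ in $\K_2(E_{\tilde v})/\ell=\K_2(F_v)/\ell$. By $(\ast)$, this equals $\{a,b\}$. So \eqref{eq goal} holds. \qed

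\section{Applications}\label{sec appl}

\subsection{Curves over number fields}

The next theorem, with Example~\ref{ex}, completes the proof of Theorem~\ref{thm A}.

\begin{thm}\label{thm global}
Let $F$ be a non-real function field in one variable over a number field $k$. Let $X$ be admissible over $F$, with $X(F\otimes_k\bar k)\neq\emptyset$. Then $\N_2(X/F)=\K_2(F)$.
\end{thm}

\begin{proof}
We may assume that $k$ is algebraically closed in $F$. Fix $\ell$. As $F$ is non-real, $\mathrm{cd}_\ell(F)\leqslant3$. By Proposition~\ref{prop h1}, we must show that $\h_1(\KC^3(X/F))=0$. For a place $v$ of $k$, let $k_{(v)}$ be the algebraic closure of $k$ in $k_v$, and put $F_{(v)}=F\otimes_kk_{(v)}$.

$\diamond$ We first show that $\h_1(\KC^3(X/F_{(v)}))=0$ for all $v$. If $v$ is archimedean, then $F_{(v)}$ is non-real and has cohomological dimension $1$, so the whole complex is zero.

Let $v$ be finite and $\alpha\in\K_2(F_{(v)})$. By Theorem~\ref{thm curves}, $\alpha$ becomes a sum of norms from points of $X$ over the fraction field of $F\otimes_kk_v$. This relation already holds over $F_{(v)}(V)$, for a smooth $k_{(v)}$-variety $V$ whose function field is a subfield of $k_v$. Then $V$ has a $k_v$-point. By Hensel's lemma and the density of $k_{(v)}$ in $k_v$, it has a $k_{(v)}$-point. Lemma~\ref{lem spec} gives $\alpha\in\N_2(X/F_{(v)})$, and Proposition~\ref{prop h1} gives the claim.

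$\diamond$ Let $S$ be the smooth projective curve of $F$, and let $\cX\to S$ be a flat projective model of $X$. Apply Theorem~\ref{thm descent} in case (G) to $S$ and to its finite closed subschemes $T$. The quotient of $C(\cX/S)$ by the union of the $C(\cX_T/T)$ is acyclic. This means that the map
\[ \KC^3(X/F)[1]\longrightarrow\bigoplus_vQ_v \]
is a quasi-isomorphism, where $Q_v$ is the quotient of $\KC^2(\cX_{k_v}/S_{k_v})$ by the terms lying above closed points of $S$.

The component at $v$ is extension of scalars from $k$ to $k_v$. It factors through extension of scalars to $k_{(v)}$, that is, through $\KC^3(X/F_{(v)})[1]$. By the first part, it kills $\h_1(\KC^3(X/F))$. This holds for every $v$, so that group is zero.
\end{proof}

\subsection{Comments}

\paragraph{Real fields.}
Theorem~\ref{thm global} fails for every real field $F$. Take the conic $x^2+y^2+z^2=0$. Cup product with $(-1,-1)$ kills all norms from its closed points. It does not kill $\{-1,-1\}$, as one sees over a real closure.

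\paragraph{Algebraic extensions.}
The property $C_1^2$ passes to algebraic extensions, since a hypersurface and a symbol are defined over a finite subextension. So Theorem~\ref{thm A} also applies to the fraction field of the henselization at a closed point of a normal two-dimensional scheme, flat and of finite type over $\mathbb{Z}_p$.

\paragraph{What is not proved here.}
We have only considered the case $i=1$ of the conjecture. For $p$-adic function fields in $n\geqslant2$ variables, the $p$-primary part of $C_1^{n+1}$ is missing. Propositions~\ref{prop h1}, \ref{prop fixed} and \ref{prop top} apply to such fields with $\ell=p$. The restriction $\ell\neq p$ in Theorem~\ref{thm local} comes from the theorems of Kerz--Saito and of Gabber quoted in Subsection~\ref{subsec kato}.

\end{document}
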